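# Differentiability of the localization norm of the planar Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the localized regime, the Green function and the eigenfunctions of the Anderson model on $\mathbb Z^2$ decay like $e^{-\gamma(x)}$ for a deterministic norm $\gamma$ that depends on the energy. We prove that $\gamma$ is continuously differentiable away from the origin. Thus the limit shape of a localized eigenfunction has no corners. The result covers Gaussian and Cauchy potentials at every energy where fractional moments decay exponentially, and the uniform potential at large disorder away from the band edges. It extends the differentiability of first-passage limit shapes to a sum over paths with cancellations. We show that a corner would force subpolynomial fluctuations of the logarithm of the Green function, and that resonances rule this out.

## 1. Introduction

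An eigenfunction of a random Schrödinger operator is exponentially localized if it is bounded by a multiple of $e^{-c|x|}$. In one dimension the optimal rate is the Lyapunov exponent of a product of random matrices. In higher dimensions the rate depends on the direction, and proofs of localization [1, 2] bound it without describing it. Sharp decay is delicate already on a strip [8]. The physics literature relies on an analogy. The Green function is a sum over paths with weights of both signs, and its logarithm is expected to behave like a passage time or a polymer free energy [9, 12, 14, 18]. This analogy predicts a limit shape with a smooth boundary.

We prove that in dimension two this boundary is $C^1$. The results are as follows.

(i) The exponential decay rate of the Green function is a norm $\gamma$, and this norm is $C^1$ on $\mathbb R^2\setminus\{0\}$. Differentiability is the main result (Theorem 4.1). No curvature or other regularity of $\gamma$ is assumed.

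(ii) The rescaled sets on which a localized eigenfunction exceeds $e^{-r}$ converge, as $r\to\infty$, to a convex body with $C^1$ boundary (Corollary 4.2).

For first-passage percolation, differentiability was a long-standing question [5]. It was known at the edge of the percolation cone [4] and for continuum models [6]. A recent OpenAI manuscript [15] obtained it for planar gamma weights. Janjigian, Rassoul-Agha and Seppäläinen [10] adapted that argument to the corner growth model with general weights. These are the closest results to ours. We know of no earlier differentiability theorem for the Anderson model.

The argument of [15] relies on monotonicity. A fast path in a strip is fast regardless of the weights outside the strip, and lowering the weights makes it faster. Neither statement holds for the Green function, because contributions of different paths can cancel.

We take one idea from [15], in Lemma 5.5: a crossing that beats an extreme supporting functional can be attempted in many parallel strips, and one-sided contact with the norm makes it cheap to reach the successful strip. Three other ingredients replace monotonicity. The strips are decoupled by resampling the potential outside them. A choice of scales then shows that a corner forces subpolynomial fluctuations. Finally, resonances along the dominant paths force large fluctuations, because a suitably averaged resonance increases the logarithm of the Green function whatever the signs.

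Exponential decay of fractional moments is a hypothesis throughout. It is known at large disorder. The recent pure point theorem at all disorders [16] is a statement about spectral type, and we do not use it. We do not address strict convexity or dimensions above two.

### Organization of the paper

We quote without proof the Wegner estimate, spectral averaging and Talagrand's inequality.

- Section 2. The model, and the sense in which $-\log|G|$ is a random distance.
- Section 3. Construction of $\gamma$, with a polynomial rate of convergence.
- Section 4. Statement of the main theorem, and coordinates at a corner.
- Section 5. A corner forces subpolynomial fluctuations.
- Section 6. A variance bound from resonances, and the proof of the main theorem.
- Appendix. The quoted results and the local estimates.

### Notation and conventions

We write $|x|$ for the maximum norm and $x\sim y$ for nearest neighbors. Boxes are $B_r(x)=\{y\in\mathbb Z^2:|y-x|\le r\}$ and $B_r=B_r(0)$. The boundary $\partial A$ consists of the sites of $A$ that have a neighbor outside $A$. The norm of $L^p(\mathbb P)$ is $\|\cdot\|_p$. Constants $0<c,C<\infty$ may change from line to line.

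Events indexed by $N$ hold *with overwhelming probability* (w.o.p.) if their complements have probability $O(N^{-q})$ for every $q$. This property survives polynomially many intersections, and it is unchanged if $N$ is replaced by a positive power of $N$.

## 2. The Green function as a random distance

The Anderson operator on $\ell^2(\mathbb Z^2)$ is
$$
H\psi(x)=V_x\psi(x)-\sum_{y\sim x}\psi(y).
$$
Fix an energy $E\in\mathbb R$. Two assumptions are in force throughout.

**(A1)** The $V_x$ are i.i.d. with a density $\rho$. Moreover $\bar\rho=\|\rho\|_\infty<\infty$, and $\mathbb E|V_0|^\kappa<\infty$ for some $\kappa>0$.

**(A2)** For some $s\in(0,1)$ and all $x,y$,
$$
\sup_{\eta>0}\mathbb E\,|\langle\delta_x,(H-E-i\eta)^{-1}\delta_y\rangle|^s\le Ce^{-c|x-y|}.
$$

Let $\mu_y$ be the spectral measure of $\delta_y$. By (A2) and monotone convergence, $\int(v-E)^{-2}\mu_y(dv)<\infty$ almost surely for every $y$. Hence $H-E$ is almost surely injective, and
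$$
G(\cdot,y)=(H-E)^{-1}\delta_y
$$
exists in $\ell^2$ as the limit of the resolvents. The kernel $G$ is real and symmetric. By Fatou's lemma it obeys the bound in (A2). Put
$$
T(x,y)=-\log|G(x,y)|.
$$

For finite $A$, let $G_A$ be the inverse of the restriction of $H-E$ to $A$. It exists almost surely. Let $V'$ be a potential with the same law as $V$ that agrees with $V$ on $A$, and let $G',T'$ refer to $V'$. The choice $V'=V$ is allowed. For $x\in A$, summation by parts gives
$$
G(x,y)-\mathbf 1_A(y)G_A(x,y)=\sum_{(u,v)}G_A(x,u)G(v,y),\tag{2.1}
$$
$$
G(x,y)-\mathbf 1_A(y)G'(x,y)=\sum_{(u,v)}\big[G'(x,u)G(v,y)-G'(x,v)G(u,y)\big].\tag{2.2}
$$
Both sums run over $u\in A$, $v\notin A$, $u\sim v$.

The next lemma collects the local estimates. It is proved in the Appendix.

**Lemma 2.1.** Almost surely no entry of $G$ vanishes. For all $x,y,z$ there are functions $b_z,g_0,g_1$ of $(V_u)_{u\ne z}$ such that, with $X_z=V_z-E-b_z$,
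$$
G(z,z)=\frac1{X_z},\qquad G(x,y)=g_0+\frac{g_1}{X_z},\qquad G(x,z)G(z,y)=\frac{g_1}{X_z^2}.\tag{2.3}
$$
The following bounds hold for $r>0$, with constants that depend only on $\rho$ and $E$.

(a) $\mathbb P\{T(x,y)>T(x,z)+T(z,y)+r\}\le Ce^{-r}$.

(b) $\mathbb P\{T(x,y)>r\}\le Ce^{-cr}$ if $x=y$ or $x\sim y$.

(c) $\mathbb P\{T(x,y)<c|x-y|-r\}\le Ce^{-cr}$, and $\mathbb P\{|G_A(x,y)|>e^r\}\le Ce^{-r}$ for every finite $A\ni x,y$.

(d) Let hats refer to the potential obtained by resampling $V$ at the four neighbors of $z$. Then
$$
\mathbb P\{|\hat T(x,y)-T(x,y)|>r\}\le Ce^{-cr},\qquad \mathbb P\{|\hat b_z|\le64\bar\rho\mid V\}\ge\tfrac12.
$$

Parts (a)–(c), applied along a lattice path, give
$$
\|T(x,y)\|_p\le C_p(1+|x-y|),\qquad p<\infty.\tag{2.4}
$$
They also show that moving an endpoint by a bounded distance changes $T$ by a variable with bounded $L^p$ norms. We absorb rounding errors in this way without further comment. By (2.4), the complement of an overwhelming event contributes $o(1)$ to the expectations below.

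**Lemma 2.2.** Let $\lambda=\log^2N$. W.o.p. the following hold for all $x,y,z\in B_N$:
$$
T(x,y)\le T(x,z)+T(z,y)+\lambda,\tag{2.5}
$$
$$
c|x-y|-\lambda\le T(x,y)\le C\lambda(1+|x-y|),\tag{2.6}
$$
$$
|G(x,y)-G_{B_r(x)}(x,y)|\le e^{3\lambda-cr}\qquad\text{if }2|x-y|\le r\le N.\tag{2.7}
$$
If $V'$ has the law of $V$, then w.o.p., for all $A\subset B_{N-1}$ on which $V'=V$, all $x\in A$ and all $y\in B_N$,
$$
|G(x,y)-\mathbf 1_A(y)G'(x,y)|\le\exp\Big(3\lambda-\min_{u\in\partial A}\big[T'(x,u)+T(u,y)\big]\Big).\tag{2.8}
$$

*Proof.* Use Lemma 2.1 with $r=\lambda$ and a union bound. This gives (2.5) and (2.6), and together with (2.1) it gives (2.7). It also gives $T(u,v)\le\lambda$ for neighbors. Thus moving an endpoint to a neighbor changes $T$ or $T'$ by at most $2\lambda$. Replace $v$ by $u$ in (2.2), which has fewer than $e^\lambda$ terms. ∎

Taking $V'=V$ in (2.8) yields a substitute for geodesics. If $x\in A$ and $y\notin A$, then
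$$
T(x,u)+T(u,y)\le T(x,y)+3\lambda\quad\text{for some }u\in\partial A.\tag{2.9}
$$

## 3. The localization norm

**Theorem 3.1.** There is a deterministic norm $\gamma=\gamma_E$ on $\mathbb R^2$ with these properties.

(a) $\mathbb ET(0,x)\ge\gamma(x)-C$ for all $x\in\mathbb Z^2$.

(b) W.o.p. as $R\to\infty$, $|T(x,y)-\gamma(y-x)|\le R^{0.99}$ for all $x,y\in B_R$.

**Corollary 3.2.** Suppose (A2) holds at each energy of an interval $I$. Then almost surely every eigenfunction $\psi$ with eigenvalue $E\in I$ satisfies
$$
-\log|\psi(x)|=\gamma_E(x)+O(|x|^{0.99})\qquad\text{as }|x|\to\infty.
$$

These statements are preliminary to the main theorem, and any exponent below $1$ would serve. Deducing a rate from concentration follows the approach of Kesten [11] and Alexander [3] in first-passage percolation.

*Proof of Theorem 3.1.* **Step 1: the norm.** By Lemma 2.1, for a large constant $C$ the function $h(x)=\mathbb ET(0,x)+C$ is even and subadditive, and $c|x|\le h(x)\le C(1+|x|)$. Therefore $\gamma(x)=\lim_k h(kx)/k$ extends to a norm, $\gamma\le h$, and $h(x)/\gamma(x)\to1$ as $|x|\to\infty$. This proves (a).

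**Step 2: chains.** Work on the event of Lemma 2.2 with $N=R^2$. Let $x,y\in B_R$, and let $L$ be an integer with $R^{1/20}\le L\le R$. Start from $u_0=x$. While $|u_i-y|>L$, apply (2.9) to $u_i$, $y$ and $A=B_L(u_i)$ to obtain $u_{i+1}$.

By (2.6), each step lowers $T(u_i,y)$ by at least $cL$. The procedure thus stops after $k\le C\lambda R/L$ steps and stays in $B_{C\lambda R}$. It gives $|u_i-u_{i-1}|=L$, $|u_k-y|\le L$, and
$$
\sum_{i=1}^kT(u_{i-1},u_i)+T(u_k,y)\le T(x,y)+3\lambda k.\tag{3.1}
$$

**Step 3: concentration.** We show that w.o.p.
$$
|T(x,y)-h(y-x)|\le R^{0.96}\qquad\text{for all }x,y\in B_R.\tag{3.2}
$$
Take $L=\lceil R^{1/20}\rceil$. For $|u-v|\le L$, let $\omega(u,v)$ be $5\lambda-\log|G_{B_{L^2}(u)}(u,v)|$, truncated to $[1,L^2]$. By (2.6) and (2.7),
$$
T(u,v)+4\lambda\le\omega(u,v)\le T(u,v)+6\lambda\qquad\text{for }u,v\in B_N.
$$
Let $T^*$ be the least total $\omega$-weight of a chain from $x$ to $y$ that has at least one step and whose steps have length at most $L$. We always have $T^*\le CRL$. A minimizing chain therefore has at most $CRL$ steps, stays in $B_N$, and leaves each site at most once. By (2.5) and (3.1),
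$$
T(x,y)\le T^*\le T(x,y)+C\lambda^2R/L.
$$

Let $\alpha_z$ be $L^2$ times the number of steps of the minimizing chain that start in $B_{L^2}(z)$. Changing the potential on a set $S$ raises $T^*$ by at most $\sum_{z\in S}\alpha_z$. We have $\alpha_z\le CL^6$ and $\sum\alpha_z\le CRL^7$, so $\sum\alpha_z^2\le CR^{1.65}$. By Talagrand's inequality (A.2), $T^*$ is w.o.p. within $R^{0.9}$ of its median. Together with (2.4), this proves (3.2).

**Step 4: the mean.** Define the norm
$$
\gamma_L(x)=\min\Big\{\sum_i\theta_ih(v_i):\ x=\sum_i\theta_iv_i,\ \theta_i\ge0,\ v_i\in\mathbb Z^2,\ |v_i|=L\Big\}.
$$
Then $\gamma_L\ge\gamma$ and $\gamma_L\to\gamma$. Two terms suffice in the minimum, so subadditivity gives $h(x)\le\gamma_L(x)+CL$.

Let $|y|=R=L^2$ and use (3.1) with $x=0$. Apply (3.2) at scale $L$ to each step and at scale $R$ to $T(0,y)$. This gives $h(y)\ge(1-CL^{-0.04})\gamma_L(y)$, and hence
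$$
\gamma_{L^2}\ge(1-CL^{-0.04})\gamma_L.
$$
Iteration yields $\gamma\ge(1-CL^{-0.04})\gamma_L$. With $L=\lceil R^{1/2}\rceil$ we obtain $0\le h-\gamma\le CR^{0.98}$ on $B_{2R}$. Now (b) follows from (3.2). ∎

*Proof of Corollary 3.2.* We use the argument of Simon and Wolff [17]. Fix $z$, and obtain $H^\circ$ from $H$ by replacing $V_z$ with an independent copy. Call $E\in I$ good if $H^\circ-E$ is injective and $(H^\circ-E)^{-1}\delta_z$ exists and has the stated asymptotics.

By Theorem 3.1, Borel–Cantelli and Fubini, the remaining energies almost surely form a Lebesgue null set. This set does not depend on $V_z$. By spectral averaging it is almost surely $\mu_z$-null.

If $H\psi=E\psi$ with $E\in I$ and $\psi(z)\ne0$, then $\mu_z\{E\}>0$, so $E$ is good. Since $(H^\circ-E)\psi$ is a multiple of $\delta_z$, the function $\psi$ is a multiple of $(H^\circ-E)^{-1}\delta_z$. Take the union over $z$. ∎

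## 4. Differentiability of the localization norm

The last assumption ensures that a single site can be resonant at energy $E$.

**(A3)** The density $\rho$ is essentially bounded away from zero on $[E-66\bar\rho,\,E+66\bar\rho]$.

**Theorem 4.1.** Under (A1)–(A3), the norm $\gamma_E$ is continuously differentiable on $\mathbb R^2\setminus\{0\}$.

Combining this with Corollary 3.2 gives the statement about eigenfunctions.

**Corollary 4.2.** Suppose (A2) and (A3) hold at each energy of an interval $I$. Then almost surely, for every eigenfunction $\psi$ with eigenvalue $E\in I$, the sets $r^{-1}\{x:|\psi(x)|\ge e^{-r}\}$ converge in Hausdorff distance as $r\to\infty$. The limit is $\{\gamma_E\le1\}$, whose boundary is a $C^1$ curve.

**Remark 4.3 (Examples).** Assumption (A2) holds at all energies when $\bar\rho$ is small enough [1, 2]. Gaussian and Cauchy potentials satisfy (A1) and (A3) at every energy and every disorder. At large disorder the theorem therefore applies to their whole spectrum. For the uniform law on $[-\nu,\nu]$ with $\nu$ large, it applies when $|E|\le\nu-33/\nu$.

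**Remark 4.4.** To leading order at large disorder, perturbation theory suggests the rate $(|x_1|+|x_2|)\log\nu$, which has corners on the axes. These corners are absent at finite disorder: Theorem 4.1 and lattice symmetry give $\gamma_E(1,\varepsilon)=\gamma_E(1,0)+o(\varepsilon)$.

A convex function that is differentiable on an open set is $C^1$ there. To prove Theorem 4.1, we therefore suppose that $\gamma$ is not differentiable at a point $\xi$ with $\gamma(\xi)=1$. The subdifferential at $\xi$ is then a segment with distinct endpoints $\ell_-,\ell_+$. Use
$$
t=\tfrac12(\ell_++\ell_-),\qquad m=\tfrac12(\ell_+-\ell_-)
$$
as linear coordinates on $\mathbb R^2$. In these coordinates $\xi=(1,0)$, and
$$
\gamma(t,m)\ge|t|+|m|,\qquad\gamma(1,m)=1+|m|+o(|m|)\quad\text{as }m\to0.\tag{4.1}
$$
The first relation holds because $\pm\ell_\pm\le\gamma$. The second is the formula for one-sided derivatives of a convex function.

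Let $[t,m]$ be a lattice point nearest to the point with coordinates $(t,m)$. Define the *excess* and the *loss* by
$$
\Delta(x,y)=T(x,y)-t(y-x),\qquad\Lambda(r)=\Delta(0,[r,0])^+.
$$

## 5. Fluctuations in the direction of a corner

Assumption (A3) is not needed in this section.

**Proposition 5.1.** If $\gamma$ is not differentiable at $\xi$, then $\|\Lambda(r)\|_p=O(r^\varepsilon)$ as $r\to\infty$, for all $\varepsilon>0$ and $p<\infty$.

We measure both the excess and transverse distances in units of the typical loss $w$ at length $n$. On this scale no pair of points does better than the bound (4.1). From this we deduce that the loss itself is $o(w)$.

### 5.1. Admissible scales

Fix $a\in(0,\frac12)$ and an integer $p>1/a$. The function $\phi(\theta)=\max(\theta^a,\theta^{0.995})$ satisfies $\phi(\theta\theta')\le\phi(\theta)\phi(\theta')$. Call a sequence of pairs $(n,w)$ with $n\to\infty$ *admissible* if
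$$
n^a\le w\le Cn^{0.99},\qquad\|\Lambda(r)\|_p\le C\phi(r/n)\,w+C\quad\text{for all }r\ge0.\tag{5.1}
$$
In Lemmas 5.2–5.6, limits are taken along an admissible sequence with all other parameters fixed. We work on the event of Lemma 2.2 with $N=n^2$, so $\lambda\log n=o(w)$.

Inequalities (2.5) and (2.9) also hold for $\Delta$. Theorem 3.1(a) and (4.1) give
$$
\mathbb E\Delta(x,y)\ge|m(y-x)|-C.\tag{5.2}
$$
Put $\tau=w\log n$ and let $C_0$ be the value of $\gamma$ at $(t,m)=(0,1)$. By Theorem 3.1(b) and (4.1), w.o.p. all $x,y\in B_N$ with $|m(y-x)|=O(w)$ satisfy
$$
\Delta(x,y)\le C_0|m(y-x)|+o(w)\qquad\text{if }t(y-x)=O(1),\tag{5.3}
$$
$$
\Delta(x,y)=|m(y-x)|+o(w)\qquad\text{if }t(y-x)=\tau+O(1).\tag{5.4}
$$

For an interval $I$ and a level $m_0$, let
$$
\mathcal L(I,m_0)=\sup\{\Delta([r,m_0],[r',m_0])^+:\ r,r'\in I,\ r\le r'\}.
$$

**Lemma 5.2.** If $I$ has length $\theta n$, then $\|\mathcal L(I,m_0)\|_p\le C\phi(\theta)w+o(w)$.

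*Proof.* Bisect $I$ until the pieces have length at most one. Up to bounded end errors, every subinterval is a union of dyadic pieces, at most two from each generation. By (2.5), $\mathcal L$ is at most $C\lambda\log n$ plus twice the sum over generations of the largest loss in each. Hence
$$
\|\mathcal L\|_p\le C\sum_k2^{k/p}\big(\phi(\theta)2^{-ka}w+1\big)+o(w).
$$
Since $1/p<a$, the first terms form a convergent series. The second terms sum to $O(n^{1/p})=o(w)$. ∎

### 5.2. Absence of gains

Define a strip and the largest gain in it by
$$
D(M,K)=\{x\in\mathbb Z^2:|t(x)|\le Mn,\ |m(x)|\le Kw\},
$$
$$
\Gamma(M,K)=\max_{x,y\in D(M,K)}\big(|t(y-x)|+|m(y-x)|-T(x,y)\big)^+.
$$

**Lemma 5.3.** $\limsup\mathbb E\Gamma(M,K)/w\le C_M$, where $C_M$ does not depend on $K$.

*Proof.* Let $\Gamma_\pm$ be the maximum of $\pm m(y-x)-\Delta(x,y)$ over $x,y\in D(M,K)$. By symmetry of $T$, we have $\Gamma=\max(\Gamma_+,\Gamma_-,0)$. Also $\Gamma_\pm\ge-C\lambda$, so it is enough to bound $\mathbb E\Gamma_\pm$.

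Put $x_0=[-2Mn,-Kw]$ and $x_1=[2Mn,Kw]$. Given $x,y\in D(M,K)$, apply (2.5) along
$$
x_0,\quad[t(x)-\tau,-Kw],\quad x,\quad y,\quad[t(y)+\tau,Kw],\quad x_1.
$$
Let $I$ be the interval with endpoints $\pm2Mn$. Using (5.4) and optimizing over $x,y$ gives
$$
\Delta(x_0,x_1)\le2Kw-\Gamma_++\mathcal L(I,-Kw)+\mathcal L(I,Kw)+o(w).
$$
By (5.2), the left side has mean at least $2Kw-C$. Lemma 5.2 now bounds $\mathbb E\Gamma_+$. Exchanging $\ell_+$ and $\ell_-$ bounds $\mathbb E\Gamma_-$. ∎

The next lemma says that parallel strips provide nearly independent trials.

**Lemma 5.4.** Fix $\theta,K>0$, $J\in\mathbb N$, $|\beta|\le K/2$ and $\sigma\le K/2$. Let
$$
y=[\theta n,\beta w],\qquad z_j=[0,3jKw],\qquad\Delta_j=\Delta(z_j,z_j+y).
$$
Then
$$
\mathbb P\Big\{\min_{1\le j\le J}\Delta_j>\sigma w+1\Big\}\le\mathbb P\{\Delta(0,y)>\sigma w\}^J+2J\,\mathbb P\{\Gamma(2\theta,K)>Kw/4\}+o(1).
$$

*Proof.* Let $A=D(2\theta,K)$. A site $u\in\partial A$ has $|m(u)|\ge Kw-O(1)$ or $|t(u)|\ge2\theta n-O(1)$. In either case, for large $n$,
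$$
|t(u)|+|m(u)|+|t(y-u)|+|m(y-u)|\ge t(y)+\tfrac32Kw-O(1).\tag{5.5}
$$
Suppose $V'=V$ on $A$, and that $\Gamma(2\theta,K)\le Kw/4$ for both potentials. Then (2.8) and (5.5) give
$$
|G(0,y)-G'(0,y)|\le e^{-t(y)-Kw+o(w)}.
$$
Since $\sigma\le K/2$, the inequality $\Delta'(0,y)\le\sigma w$ then implies $\Delta(0,y)\le\sigma w+1$.

The sets $z_j+A$ are disjoint. Let $V^{(j)}$ agree with $V$ on $z_j+A$ and consist of fresh independent variables elsewhere. The potentials $V^{(j)}$ are independent, and each has the law of $V$. Apply the comparison above in each of the $J$ strips. ∎

**Lemma 5.5.** For all $M,K>0$, $\Gamma(M,K)/w\to0$ in probability.

*Proof.* First fix $\theta>0$ and $\beta\in\mathbb R$, and let $y=[\theta n,\beta w]$. We claim that for every $\eta>0$,
$$
\mathbb P\{\Delta(0,y)\le(|\beta|-2\eta)w\}\to0.\tag{5.6}
$$
We may assume $\beta\ge0$. Suppose the probability is at least $\pi>0$ along a subsequence. In the notation of Lemma 5.4, put $Y=\min_j\Delta_j/w-\beta$.

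Let $x_0=[-\tau,0]$ and $x_1=[\theta n+\tau,(3JK+\beta)w]$. Pass from $x_0$ to $x_1$ through $z_j$ and $z_j+y$, for the best $j$. By (5.4),
$$
\Delta(x_0,x_1)\le m(x_1-x_0)+wY+o(w).
$$
Thus (5.2) gives $\mathbb EY\ge-o(1)$.

On the other hand, passing from $0$ to $y$ through $[\theta n-\tau,0]$ shows that $\limsup\|Y^+\|_2\le C_\theta$, with $C_\theta$ independent of $J$ and $K$. Lemmas 5.3 and 5.4, with $\sigma=\beta-2\eta$, give
$$
\delta:=\mathbb P\{Y>-\eta\}\le(1-\pi)^J+C_\theta J/K+o(1).
$$
Therefore $\mathbb EY\le-\eta(1-\delta)+C_\theta\delta^{1/2}+o(1)$. Choosing $J$ and then $K$ large makes this less than $-\eta/2$. This contradiction proves (5.6).

For uniformity in the endpoints, fix small $\theta,\eta>0$. Consider the finitely many grid points $[i\theta n,j\eta w]$ with $|i\theta|\le M+3$ and $|j\eta|\le K+1$. Let $\mathcal L^*$ be the maximum of $\mathcal L(I,m_0)$ over grid intervals of length $2\theta n$ and grid levels. By Lemma 5.2,
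$$
\|\mathcal L^*\|_p\le C_{M,K}(\eta\theta)^{-1/p}\theta^aw+o(w).\tag{5.7}
$$

Take $x,y\in D(M,K)$ with $t(x)\le t(y)$. Choose a grid point $\bar x$ before $x$ and a grid point $\bar y$ after $y$, at $t$-distance between $\theta n$ and $2\theta n$ and at $m$-distance at most $\eta w$. Follow the grid level and use (5.4) for the remaining time $\tau$. This shows that $\Delta(\bar x,x)$ and $\Delta(y,\bar y)$ are at most $\mathcal L^*+\eta w+o(w)$. Consequently
$$
|m(y-x)|-\Delta(x,y)\le|m(\bar y-\bar x)|-\Delta(\bar x,\bar y)+2\mathcal L^*+4\eta w+o(w).
$$
Apply (5.6) to each pair of grid points. Then let $\theta\to0$ in (5.7), and finally let $\eta\to0$. ∎

### 5.3. Absence of losses

We also need independence in the $t$-direction. Suppose $y-x=[\theta n,0]+O(1)$. Then w.o.p. $T(x,y)\le2\theta n$. By (2.7), replacing $G$ with $G_{B_r(x)}$, where $r=\lceil C\theta n\rceil$, changes $\Delta(x,y)$ by at most one w.o.p. Call the result the *local version* of $\Delta(x,y)$.

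There is an integer $d$, independent of $\theta$, such that the boxes $B_r(x)$ are disjoint when the values $t(x)$ differ by at least $d\theta n-O(1)$. The corresponding local versions are independent.

**Lemma 5.6.** For every $\theta>0$, $\Lambda(\theta n)/w\to0$ in probability.

*Proof.* Write $L=\theta n$ and $C_1=5C_0+4$. We first show that for every $\eta\in(0,1)$,
$$
\liminf\pi_n\ge128^{-2d},\qquad\text{where }\pi_n=\mathbb P\{\Delta(0,[L,0])\le2C_1\eta w\}.\tag{5.8}
$$
The lower bound does not depend on $\eta$.

Since $\phi(k\theta)=o(k)$, we can fix $k$ so that $\mathbb E\Lambda(kL)\le\eta kw/2$ for large $n$. Let $y=[kL,0]$. By Markov's inequality and Lemma 5.5, with probability at least $\frac12-o(1)$,
$$
\Delta(0,y)\le\eta kw\qquad\text{and}\qquad\Gamma(k\theta+1,k)=o(w).
$$
On this event, apply (2.9) successively to the sets
$$
A_i=\{x:-kL\le t(x)\le iL,\ |m(x)|\le kw\},\qquad1\le i<k.
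$$
We obtain $x_0=0$, points $x_i\in\partial A_i$, and $x_k=y$, such that
$$
\sum_{i=1}^k\Delta(x_{i-1},x_i)\le\eta kw+o(w).\tag{5.9}
$$

Put $v_i=x_i-x_{i-1}$. The $i$th summand is at least $|m(v_i)|+|t(v_i)|-t(v_i)-o(w)$. So no $x_i$ lies on a lateral side or on the back side of $A_i$, and therefore $t(x_i)=iL+O(1)$. It also follows that $\sum|m(v_i)|\le\eta kw+o(w)$.

At least $k/2$ of the summands in (5.9) are at most $3\eta w$. For each such index, $|m(v_i)|\le3\eta w+o(w)$. With $j_i=\lfloor m(x_{i-1})/(\eta w)\rfloor$, inequality (5.3) then gives
$$
\Delta\big([(i-1)L,j_i\eta w],\,[iL,j_i\eta w]\big)\le C_1\eta w.\tag{5.10}
$$

We have $j_1=0$ and $\sum|j_{i+1}-j_i|\le3k$. There are at most $2^k\binom{4k}k\le32^k$ such sequences, and at most $2^k$ choices for the set of indices satisfying (5.10). At least $k/(2d)$ of these indices lie in one residue class modulo $d$. Passing to local versions, we obtain
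$$
\tfrac12-o(1)\le64^k(\pi_n+o(1))^{k/(2d)}+o(1).
$$
This proves (5.8).

Now apply Lemma 5.4 with $\beta=0$, $\sigma=2C_1\eta$ and $K=4C_1\eta$. Its middle term vanishes by Lemma 5.5. Thus with probability at least $1-(1-128^{-2d})^J-o(1)$, some $\Delta_j$ is at most $\sigma w+1$. Connecting to that strip by (5.3) gives $\Lambda(L)\le CJ\eta w$. Let $\eta\to0$ and then $J\to\infty$. ∎

*Proof of Proposition 5.1.* Suppose the claim fails for some $\varepsilon$ and $p$. It still fails if we decrease $\varepsilon$ or increase $p$. So assume that $a=\varepsilon/2<\frac12$ and that $p>1/a$ is an integer. Put $f(r)=\|\Lambda(r)\|_p$. Then $f(n_0)\ge n_0^{2a}$ along a sequence $n_0\to\infty$, while $f(r)\le C(1+r)^{0.99}$ by Theorem 3.1.

We select scales in the manner of Pólya peaks. For each $n_0$ choose $n\ge1$ such that
$$
\frac{f(n)}{\phi(n/n_0)}\ge\frac12\sup_{r\ge1}\frac{f(r)}{\phi(r/n_0)},
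$$
and put $w=f(n)$. The supremum is finite. Submultiplicativity of $\phi$ gives $f(r)\le2\phi(r/n)w$ for $r\ge1$. Taking $r=n_0$ in the supremum gives $w\ge\frac12n_0^an^a$. Hence $n\to\infty$, and the sequence $(n,w)$ is admissible.

Fix $M\in\mathbb N$ and split the segment from $0$ to $[n,0]$ into $M$ equal pieces. Let $\Lambda_i$ be the positive part of the local version of the excess of the $i$th piece, truncated at $n$. Then
$$
w\le\Big\|\sum_{i=1}^M\Lambda_i\Big\|_p+o(w),\qquad\|\Lambda_i\|_p\le2M^{-a}w+C.
$$
By Lemma 5.6, $\Lambda_i/w\to0$ in probability, and hence in $L^q$ for $q<p$.

Within a residue class modulo $d$ the $\Lambda_i$ are independent. In the $p$th moment of their sum, all mixed terms are therefore $o(w^p)$. Summing over the classes gives
$$
w\le2d\,M^{1/p-a}w+o(w).
$$
This is false for large $M$. ∎

## 6. Resonances and a lower bound on the variance

Given $y$, call a site $z$ *$\delta$-pivotal* if
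$$
\mathbb P\big\{|G(0,z)G(z,y)|\ge\delta\,|G(0,y)|\big\}\ge\delta.
$$

**Proposition 6.1.** Assume (A1)–(A3). There are constants $\delta_0>0$ and $C_*<\infty$, depending only on $\rho$ and $E$, with the following property. Fix $\varepsilon>0$ and let $N$ be large. Let $y\in B_N$ and $1/N\le\delta\le\delta_0$. If $Z\subset B_N$ is a set of $\delta$-pivotal sites at mutual distances at least $N^\varepsilon$, then
$$
\operatorname{Var}T(0,y)\ge\delta^{C_*}|Z|.
$$

Summing contributions of individual sites is familiar from Newman and Piza [13], and Binder, Goldstein and Voda [7] use logarithmic potentials to bound fluctuations of Green functions. Here the test variable at $z$ is centered at the random resonant value $E+b_z$. This choice gives its covariance with $\log|G(0,y)|$ a definite sign.

*Proof.* Fix $z\in Z$ and use (2.3) with $x=0$. Since $g_1\ne0$, we can set $\zeta=g_0/g_1$. Then
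$$
\log|G(0,y)|=\log|g_1|+\log|\zeta+1/X_z|,\qquad
\Pi:=\Big|\frac{G(0,z)G(z,y)}{G(0,y)}\Big|=\frac1{|X_z|\,|1+\zeta X_z|}.
$$

**Step 1.** We show that
$$
\mathbb P\{|\zeta|\le\delta^{-C},\ |b_z|\le64\bar\rho\}\ge\delta/8.\tag{6.1}
$$
Resample the neighbors of $z$. By Lemma 2.1(d), the event $\{\Pi\ge\delta,\ |\hat b_z|\le64\bar\rho\}$ has probability at least $\delta/2$. By the same lemma, $\hat\Pi\ge\delta^C\Pi$ outside an event of probability $\delta/4$. The resampled potential has the law of $V$, so
$$
\mathbb P\{\Pi\ge\delta^{C+1},\ |b_z|\le64\bar\rho\}\ge\delta/4.
$$
Outside an event of probability $4\bar\rho\delta^2$, either $\zeta=0$ or both $|X_z|$ and $|X_z+1/\zeta|$ are at least $\delta^2$. In both cases $|\zeta|\le\delta^{-4}/\Pi$. This proves (6.1).

**Step 2.** Consider the difference of two uniform densities and its logarithmic integral:
$$
q(v)=\frac1{\bar\rho}\mathbf 1\{|v|\le\bar\rho/2\}-\frac1{2\bar\rho}\mathbf 1\{|v|\le\bar\rho\},\qquad
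\Psi(\zeta)=\int q(v)\log|\zeta+1/v|\,dv.
$$
Let $U(r)=\frac12\int_{-1}^1\log|1+r/v|\,dv$. This function is even, and for $r>0$, $r\ne1$,
$$
U'(r)=\frac12\log\Big|\frac{1+r}{1-r}\Big|\ge\min(r,1/r).
$$
Because $\int q=0$, we have $\Psi(\zeta)=U(2r)-U(r)$ with $r=1/(\bar\rho|\zeta|)$. Also $\Psi(0)=\log2$. Therefore
$$
\Psi(\zeta)\ge\frac c{1+\zeta^2}\qquad\text{for every real }\zeta.\tag{6.2}
$$

Let $\chi:\mathbb R\to[0,1]$ be Lipschitz, equal to $1$ on $[-64\bar\rho,64\bar\rho]$, and zero outside $[-65\bar\rho,65\bar\rho]$. Define
$$
Y_z=\frac{\chi(b_z)\,q(V_z-E-b_z)}{\rho(V_z)}.
$$
By (A3), $|Y_z|\le C$. Integrate over $V_z$ first, and use (6.1) and (6.2). This gives
$$
\mathbb EY_z=0,\qquad\mathbb E\big[Y_z\log|G(0,y)|\big]=\mathbb E[\chi(b_z)\Psi(\zeta)]\ge\delta^C.\tag{6.3}
$$

**Step 3.** We may assume $\varepsilon<1$. Let $r=\lfloor N^\varepsilon/3\rfloor$. Define $\tilde Y_z$ like $Y_z$, with $b_z$ replaced by
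$$
\tilde b_z=V_z-E-1/G_{B_r(z)}(z,z).
$$
Like $b_z$, this quantity does not depend on $V_z$. By (2.6) and (2.7), w.o.p. $|b_z-\tilde b_z|\le e^{-cr}$. Since $\rho$ is bounded,
$$
\mathbb E|Y_z-\tilde Y_z|^2\le C\,\mathbb E\min(1,|b_z-\tilde b_z|),
$$
which is smaller than every power of $1/N$. Thus the lower bound in (6.3) holds for $\tilde Y_z$, up to a factor $\frac12$.

The variables $\tilde Y_z$, $z\in Z$, are centered and bounded. They are independent because they depend on disjoint boxes. Bessel's inequality gives
$$
\operatorname{Var}T(0,y)\ge c\sum_{z\in Z}\big(\mathbb E[\tilde Y_zT(0,y)]\big)^2\ge\delta^{C_*}|Z|.\qquad∎
$$

*Proof of Theorem 4.1.* Suppose $\gamma$ is not differentiable at $\xi$. Fix a small $\varepsilon>0$, and put $w=n^\varepsilon$ and $y=[n,0]$. By Proposition 5.1, the sequence $(n,w)$ is admissible with $a=\varepsilon$ and any integer $p>1/\varepsilon$. We bound $\operatorname{Var}T(0,y)$ from both sides.

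*Upper bound.* Write $\Delta=\Delta(0,y)$. We have $\|\Delta^+\|_2=O(w)$, and then (5.2) gives $\mathbb E\Delta^-=O(w)$. By Theorem 3.1, w.o.p. $\Delta^-\le Cn^{0.99}$. Hence
$$
\operatorname{Var}T(0,y)\le\mathbb E\Delta^2=O(n^{0.99+\varepsilon}).\tag{6.4}
$$

*Lower bound.* By Lemma 5.3 we can fix $K$ so that, with probability at least $\frac12$, the event of Lemma 2.2 occurs and
$$
\Delta\le Kw/2,\qquad\Gamma(2,K)\le Kw/4.
$$
Let $A=D(2,K)$ and $n/3\le t_0\le2n/3$. Apply (2.2) with $x=0$ and $V'=V$ to the set $\{u\in A:t(u)\le t_0\}$.

The pairs $(u,v)$ with $v\notin A$ have $u\in\partial A$. By (5.5) and the proof of (2.8), their total contribution has absolute value at most
$$
e^{-t(y)-Kw+o(w)}\le\tfrac12|G(0,y)|.
$$
The other pairs cross the line $t=t_0$ inside $A$, and there are $O(w)$ of them. By the pigeonhole principle, for large $n$ there are deterministic neighbors $z,z'$ with $t(z)=t_0+O(1)$ such that
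$$
\mathbb P\big\{|G(0,z)G(z',y)|\ge w^{-2}|G(0,y)|\big\}\ge w^{-2}.
$$
By Lemma 2.1(a) and (b), $|G(z,y)|\ge w^{-C}|G(z',y)|$ outside an event of probability $w^{-3}$. So $z$ is $w^{-C_2}$-pivotal, for a constant $C_2$ that does not depend on $\varepsilon$.

Let $t_0$ increase in steps of $w^2$. This produces at least $n/(4w^2)$ pivotal sites at mutual distances at least $w$. For small $\varepsilon$, Proposition 6.1 with $N=n^2$ gives
$$
\operatorname{Var}T(0,y)\ge\tfrac14\,n^{1-(2+C_2C_*)\varepsilon}.
$$
This contradicts (6.4) once $(3+C_2C_*)\varepsilon<0.01$. ∎

## Appendix: Auxiliary results

### A.1. Quoted results

*Spectral averaging* [2, 17]. Fix all potential values except $V_z$. Then the integral of $\mu_z$ over $V_z$, with respect to Lebesgue measure, is dominated by Lebesgue measure.

*The Wegner estimate* [2, Chapter 4]. Let $\Sigma$ be a deterministic real symmetric $k\times k$ matrix. Let $V_S$ be diagonal, with independent entries of density $\rho$. Then
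$$
\mathbb P\{\|(V_S-\Sigma)^{-1}\|>r\}\le2k\bar\rho/r.\tag{A.1}
$$

*Talagrand's inequality*, in a standard consequence of [19, Theorem 4.1.1]. Let $f$ be a function of finitely many independent variables. Suppose that for each configuration $V$ there are $\alpha_z\ge0$ with $\sum\alpha_z^2\le v$ such that $f(V')\le f(V)+\sum_z\alpha_z\mathbf 1\{V'_z\ne V_z\}$ for all $V'$. Then
$$
\mathbb P\{|f-\operatorname{med}f|>r\}\le4e^{-r^2/(4v)}.\tag{A.2}
$$

### A.2. Multi-affine polynomials

The following small-ball estimate is of a standard type.

**Lemma A.1.** Let $P\ne0$ be a real polynomial in $k$ of the potential values, of degree at most one in each. Let $\|P\|$ be the largest absolute value of a coefficient. Then
$$
\mathbb P\big\{\big|\log|P(V)|-\log\|P\|\big|>r\big\}\le C^ke^{-cr}.
$$

*Proof.* Put $\sigma=\min(\kappa,1)/3$. Since $|P|\le\|P\|\prod_i(1+|V_i|)$, we have $\mathbb E|P|^\sigma\le C^k\|P\|^\sigma$. Next,
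$$
\mathbb E|\alpha V_1+\beta|^{-\sigma}\le C\max(|\alpha|,|\beta|)^{-\sigma}.
$$
For $|\alpha|\ge|\beta|$ this holds because $\rho$ is bounded, and for $\alpha=0$ it is trivial. Otherwise put $u=\beta/\alpha$, and apply the Cauchy–Schwarz inequality to
$$
|u|^\sigma|u+V_1|^{-\sigma}\le1+|V_1|^\sigma|u+V_1|^{-\sigma}.
$$
Induction on $k$ gives $\mathbb E|P|^{-\sigma}\le C^k\|P\|^{-\sigma}$. Markov's inequality completes the proof. ∎

### A.3. Proof of Lemma 2.1

The first bound in (c) follows from (A2) and Markov's inequality. For $S\subset A$, the Schur complement formula expresses the $S\times S$ block of $G_A$ as $(V_S-\Sigma)^{-1}$, where $\Sigma$ is real, symmetric and independent of $V_S$. So (A.1) gives the second bound in (c).

By (c) and (2.1), $G_A(x,y)\to G(x,y)$ in probability as the box $A$ increases to $\mathbb Z^2$. We prove the other assertions in a large box, with constants independent of the box, and then pass to the limit.

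In the box, (2.3) is the one-site Schur formula, with
$$
b_z=\sum_{u,u'\sim z}G_{A\setminus\{z\}}(u,u').
$$
Apply (A.1) to the four neighbors of $z$, conditionally on all other potential values. This gives $\mathbb P\{|b_z|>r\}\le32\bar\rho/r$ conditionally. It proves the second part of (d), and also (b) for $x=y$.

For $x\sim y$, let $S$ consist of $x$ and its neighbors $y,u_1,u_2,u_3$. Let $Q$ be the inverse of the $S\times S$ block of $G_A$. Since $x$ has no neighbor outside $S$, we have $Q(x,y)=-1$. Cramer's rule gives $G_A(x,y)=P/\det Q$, where $P$ is multi-affine in $V_{u_1},V_{u_2},V_{u_3}$ and the coefficient of $V_{u_1}V_{u_2}V_{u_3}$ is $\pm1$. Lemma A.1 bounds $|P|$ from below.

The entries of $Q$ are sums of boundedly many constants, potential values and entries of $G_{A\setminus S}$. By (A1) and (c), $\log|\det Q|$ has an exponential upper tail. This proves (b).

If $G_A(x,z)G_A(z,y)\ne0$, then $g_1\ne0$, and (2.3) shows that $G_A(x,y)\ne0$ almost surely. Induction along a path therefore shows that these entries do not vanish. Moreover,
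$$
\frac{G_A(x,z)G_A(z,y)}{G_A(x,y)}=\frac1{X_z}-\frac{g_0}{g_0X_z+g_1}.
$$
Given $(V_u)_{u\ne z}$, each term on the right is zero or the reciprocal of a variable with density at most $\bar\rho$. This proves (a).

Given the potential off the neighbors of $z$, Cramer's rule writes $G_A(x,y)$ as a ratio of two multi-affine polynomials in four variables. Apply Lemma A.1 to both polynomials, before and after resampling. This proves the first part of (d).

Finally, (a)–(c) make $\log|G_A(x,y)|$ tight, so $G(x,y)\ne0$ almost surely. The logarithms, and the quantities $b_z,g_0,g_1$, therefore converge in probability. All the assertions pass to the limit. ∎
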